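# The Lee–Huang–Yang formula for Bose gases with partly attractive interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Yngvason conjectured in 1998 that a dilute Bose gas has energy density $4\pi a\rho^2(1+o(1))$ whenever the scattering length $a$ is positive and there is no many-body bound state. For sign-changing interactions this was known only when the attractive part is small. We prove it for finite-range interactions at every strength of attraction below the binding threshold, together with the Lee–Huang–Yang correction. More precisely, two such interactions with the same scattering length have the same energy density up to $O(\rho^{3-\delta})$, for every $\delta>0$. Hard cores are allowed. An example with infinite walls shows that the conjecture can fail exactly at the threshold.

## 1. Introduction

A *potential* is a radial measurable function $v=v_+-v_-:\mathbb R^3\to(-\infty,+\infty]$ that is bounded below and has compact support. Consider the quadratic form
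$$H_N(v)=T+V(v),\qquad T=-\sum_{j=1}^N\Delta_j,\qquad V(v)=\sum_{i<j}v(x_i-x_j).$$
We do not impose Bose symmetry, since it does not change the bottom of the spectrum. Let $E^D_{N,L}(v)$ be the Dirichlet ground state energy in a cube of side $L$. The energy density and the scattering length are
$$e_v(\rho)=\lim_{L\to\infty,\ N/L^3\to\rho}\frac{E^D_{N,L}(v)}{L^3},\qquad 8\pi a(v)=\inf_{f-1\in\dot H^1(\mathbb R^3)}\int\big(2|\nabla f|^2+vf^2\big).$$
Call $v$ *non-binding* if $H_N(v)\ge0$ on $L^2(\mathbb R^{3N})$ for every $N$. The Lee–Huang–Yang formula [11], with a power-law remainder, is
$$e_v(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}\Big)+O(\rho^{5/2+\eta}),\qquad\rho\to0. \tag{1.1}$$

### Previous results

For $v\ge0$, the leading term is due to Dyson [6] and Lieb–Yngvason [13]. The lower bound in (1.1) is due to Fournais–Solovej [7]. The upper bound is due to Yau–Yin [18] and Basti–Cenatiempo–Schlein [2] for soft potentials, and to Basti–Brooks–Cenatiempo–Olgiati–Schlein [1] in general. We use only the following case.

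**Theorem A** ([7, II, Theorem 1.3] and [2, Theorem 1.1]). *If $v\ge0$ is a bounded potential with $a(v)>0$, then (1.1) holds for some $\eta>0$.*

Lieb and Yngvason [13] conjectured that the leading term "requires only a positive scattering length *and* the absence of any many-body, negative energy bound state". Lee [10] proved the leading-order lower bound when $v_-$ is sufficiently small. Yin [19] proved the leading-order upper bound for $a>0$. He also proved the lower bound, with relative error $O(\rho^{1/17})$, when $v_-$ is sufficiently shallow or narrow. Solovej's review [16] lists the extension to negative potentials as an important open problem, with [19] as the best result. To our knowledge, (1.1) was not known for any potential with a negative part.

### New results

Write $B(z,r)$ for a ball, and $B_r=B(0,r)$.

**Definition.** A potential $v$ supported in $B_R$ is *subcritical* if $\min(v,n)-\varepsilon1_{B_R}$ is non-binding for some $n,\varepsilon\in(0,\infty)$.

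**Theorem 1.** *Let $v$ be subcritical, with scattering length $a>0$.*

1. *The Lee–Huang–Yang formula (1.1) holds for some $\eta>0$.*
2. *If $v'$ is subcritical and $a(v')=a$, then $e_v(\rho)-e_{v'}(\rho)=O(\rho^{3-\delta})$ for every $\delta>0$.*

The hypothesis $a>0$ is in fact automatic. Seiringer [15] proved that absence of bound states implies $a\ge0$, and Section 6 exhibits a bounded non-binding $w_0$ with $a(w_0)<a(v)$. The exponent $3$ is expected to be optimal, since the $\rho^3$ term is predicted to depend on more than $a$; see [16].

For the usual potentials, subcriticality only excludes the exact binding threshold.

**Proposition 2.** *Let $v$ be a potential with $v\ge c>0$ near the origin. Suppose that $v$ is bounded, or that it equals $+\infty$ on a ball $B_b$ and is bounded outside it. Then $v$ is subcritical if and only if $v_+-\lambda v_-$ is non-binding for some $\lambda>1$.*

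For such $v$, let $\lambda_c$ be the supremum of the $\lambda$ for which $v_+-\lambda v_-$ is non-binding. **Then (1.1) holds for $v_+-\lambda v_-$ for all $0\le\lambda<\lambda_c$.** For $\lambda>\lambda_c$, a gas of separated bound clusters has energy at most $-c\rho$, so (1.1) is false. The threshold cannot be included in general.

**Proposition 3.** *There is a non-binding potential with $a>0$ and $\limsup_{\rho\to0}e_v(\rho)/(4\pi a\rho^2)\le5/24$.*

This potential equals $+\infty$ on a shell. We do not decide what happens for bounded or hard-core potentials exactly at $\lambda_c$.

### Method

One step of our proof resembles the idea of Brennecke, Brooks, Caraci and Oldenburg [3], which originates in [4]. They renormalize the interaction by the two-body Schur complement $V-V\mathcal RV$, where $\mathcal R$ is a two-body resolvent with an infrared cutoff. They lift this to $N$ bodies by an exact identity, and control the three-body remainder through the ground state equation. They discard the rest of the interaction by positivity, which is not available here.

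We instead apply the Schur complement to the pair amplitude of the exact ground state. The energy of the other $N-2$ particles plays the role of the infrared cutoff. This shows that, at short distances and on spherical average, the pair density is proportional to the squared scattering solution up to $O(\rho^{3-\delta})$ (Section 5). By the Hellmann–Feynman formula, the energy is then almost constant along paths of potentials with fixed scattering length. This is a rigorous form of Tan's adiabatic relation [17]. Section 6 joins $v$ to a repulsive potential by such a path. Sections 2–4 derive the necessary a priori bounds from the absence of binding.

## 2. Preliminaries

Let $P_r=V(1_{B_r})$ count the pairs at distance at most $r$, and put $P=P_1$.

**Lemma 2.1.** *Let $r,R>0$.*

*(a) Let $Q$ be a cube of side $\ell\ge1$. Let $n_Q$ count the particles in $Q$, let $P_{r,Q}$ count the pairs in $Q$ at distance at most $r$, and let $T_Q$ be the form $\sum_j\int1_Q(x_j)|\nabla_j\psi|^2$. Then $T_Q+P_{r,Q}\ge c_r\ell^{-3}(n_Q-1)_+$.*

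*(b) $P_R\le C_{r,R}(T+P_r)$ on $L^2(\mathbb R^{3N})$.*

*Proof.* The inequality $\|u-\bar u\|_{L^6(Q)}\le C\|\nabla u\|_{L^2(Q)}$ gives, for every $x_0\in Q$,
$$\int_Q|u|^2\le C_r\ell^3\Big(\int_Q|\nabla u|^2+\int_{Q\cap B(x_0,r)}|u|^2\Big).$$
Fix which particles lie in $Q$. Take $x_0$ to be the position of the first, and apply this to each of the others. This proves (a).

For (b), use the cubes of side $R+1$ with lowest corner in $\mathbb Z^3$. They have bounded overlap, and each pair at distance at most $R$ lies in one of them. Subdivision into cubes of diameter less than $r$ gives $n_Q^2\le C(P_{r,Q}+n_Q)$. When $n_Q\ge2$, part (a) controls the last term. ∎

If $w\ge-M1_{B_R}$, then $T+V(w_+)\le H_N(w)+MP_R$. Hence $H_N(w)\ge\varepsilon P_R$ implies
$$H_N(w)\ge c\,\big(T+V(w_+)+P_R\big). \tag{2.1}$$
By Lemma 2.1(b), subcriticality therefore does not depend on the choice of $R$.

**The class $\mathcal V$.** Fix a finite list of bounded subcritical potentials supported in $B_1$. Let $\mathcal V$ consist of all bounded potentials supported in $B_1$ that lie above some convex combination of the list. There are $M,\varepsilon>0$ such that every $w\in\mathcal V$ satisfies $w\ge-M$ and $H_N(w)\ge\varepsilon P$.

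Until the end of Section 6, the chemical potential $\mu>0$ is small, $L\ge L_0(\mu)$ is large, and
$$\xi=\mu^{-1/2}.$$
Constants are independent of $\mu,L,N$. Constants and thresholds may depend on the list and on fixed parameters such as $k,\alpha,\delta$. **They are uniform in $w\in\mathcal V$, and in particular independent of $\sup w$.**

### Two bodies

For $w\in\mathcal V$, let $h=-2\Delta+w$ on $\mathbb R^3$, with form $h[\cdot]$, and put
$$\|\phi\|_*^2=\int_{B_2}\big(|\nabla\phi|^2+(1+w_+)|\phi|^2\big).$$
By (2.1) with $N=2$ and Hardy's inequality,
$$h[\phi]\ge c\big(\|\nabla\phi\|_2^2+\|\phi\|_*^2\big),\qquad\phi\in\dot H^1(\mathbb R^3). \tag{2.2}$$
Fix a smooth radial $0\le\beta\le1$, equal to $1$ on $B_1$ and supported in the interior of $B_2$. The minimizer defining $a(w)$ is $f=1-\beta-2h^{-1}\Delta\beta$. It satisfies
$$hf=0,\qquad f(y)=1-\frac{a(w)}{|y|}\ \ (|y|\ge1),\qquad\|f\|_*\le C,\qquad-C\le a(w)\le1.$$
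The scattering length is smooth under bounded perturbations supported in $B_1$, and
$$8\pi\frac{d}{ds}a(w+sq)\Big|_{s=0}=\int qf^2. \tag{2.3}$$

### A fixed number of bodies

**Lemma 2.2.** *For every $k$ and $w\in\mathcal V$ there is a translation-invariant, locally Lipschitz $\varphi$ on $\mathbb R^{3k}$ with $C_k^{-1}\le\varphi\le C_k$ and $H_k(w)\varphi\ge0$ in distributions.*

*Proof.* The inequality $(-\Delta+U)\varphi\ge0$ means $\Delta\log\varphi+|\nabla\log\varphi|^2\le U$. By convexity, a weighted geometric mean of supersolutions is a supersolution for the corresponding convex combination of potentials. It therefore suffices to treat the list. By (2.1), it suffices to treat each bounded $w$ supported in $B_1$ such that $\lambda w$ is non-binding for some $\lambda>1$. We do so by induction on $k$. The case $k=1$ is trivial.

Choose $\theta\in(1/\lambda,1)$. For a partition $\pi=\{I,I^c\}$ into nonempty sets, let $\varphi_\pi$ be the product of the supersolutions for $w/\theta$ in the two groups. For $\eta>0$ put
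$$\psi_\pi=\varphi_\pi^\theta\Big(\eta+\sum_{i\in I,\,j\notin I}\min\Big\{1,\frac2{|x_i-x_j|}\Big\}\Big)^{1-\theta},\qquad\psi=\min_\pi\psi_\pi.$$
The bracket is superharmonic. Thus $\psi_\pi$ is a supersolution for $H_k(w)$ with the interactions between the two groups omitted.

If some distance between the groups is at most $2$, then $\psi_\pi\ge c$, independently of $\eta$. If the configuration has diameter greater than $D$, some partition has all such distances at least $D/k$. In that case $\psi\le C(\eta+1/D)^{1-\theta}$. Fix $\eta$ and $D$ so that this is less than $c$.

Outside $\Omega=\{\operatorname{diam}\le D\}$, the minimum is then attained only by partitions into non-interacting groups. A minimum of supersolutions is a supersolution, so $H_k(w)\psi\ge0$ there. Everywhere we have $-\Delta\psi_\pi\ge-C$, and hence $-\Delta\psi\ge-C$. Consequently
$$H_k(w)\psi\ge-C_01_\Omega,\qquad c\le\psi\le C.$$

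Now work in relative coordinates. There $\Omega$ is compact, the dimension is $3k-3\ge3$, and $H_k(w)\ge(1-1/\lambda)(-\Delta)$. Let $u_R\ge0$ solve $H_k(w)u_R=1_\Omega$ in a large ball of radius $R$, with Dirichlet conditions. Hardy's inequality bounds $u_R$ in $\dot H^1$, uniformly in $R$. By local elliptic estimates, $u_R\le C\psi$ near $\Omega$. The weak maximum principle, valid because the operator is coercive, extends this bound to the whole ball. A subsequential limit is a bounded solution $u\ge0$ of $H_k(w)u=1_\Omega$. Take $\varphi=\psi+C_0u$. ∎

### The torus

Let $\Lambda=\mathbb R^3/L\mathbb Z^3$. From here through Section 6, $H_N$ is the Hamiltonian on $\Lambda^N$, and $E_N$ is its lowest eigenvalue, with $E_0=0$. Put
$$G_L^P(w,\mu)=\inf_{N\ge0}(E_N-\mu N),\qquad G^D_L(w,\mu)=\inf_{N\ge0}(E^D_{N,L}-\mu N).$$

For a weight $\omega>0$ on $\Lambda$, define
$$T_\omega=-\sum_j\nabla_j\cdot\omega(x_j)\nabla_j,\quad P_\omega=\sum_{i<j}\omega(x_i)1_{\{|x_i-x_j|\le1\}},\quad N_\omega=\sum_j\omega(x_j).$$
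Suppose that $\omega$ varies by at most a factor $2$ over distances up to $\xi$. Tile $\Lambda$ by cubes whose side is a small multiple of $\mu^{-1/3}$ and apply Lemma 2.1(a). For every fixed $b>0$ this gives
$$T_\omega+P_\omega\ge b\mu N_\omega-C_b\mu^2\int_\Lambda\omega. \tag{2.4}$$

We use geometric localization (see [12]). Given a Lipschitz function $\vartheta:\Lambda\to[0,\pi/2]$, put $s_j=\sin\vartheta(x_j)$, $c_j=\cos\vartheta(x_j)$ and
$$J_I=\prod_{j\in I}s_j\prod_{j\notin I}c_j,\qquad I\subset\{1,\dots,N\}.$$
Then $\sum_IJ_I^2=1$ and $\sum_I|\nabla J_I|^2=\sum_j|\nabla\vartheta(x_j)|^2$. If $H_I(u)$ is the Hamiltonian of the particles in $I$, then
$$\sum_I\langle J_I\psi,(H_I(u)-\mu|I|)J_I\psi\rangle=\sum_j\|\nabla_j(s_j\psi)\|^2+\Big\langle\psi,\Big(\sum_{i<j}s_i^2s_j^2u(x_i-x_j)-\mu\sum_js_j^2\Big)\psi\Big\rangle. \tag{2.5}$$

**Lemma 2.3.** *For $w\in\mathcal V$ and all $N$,*
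$$H_N\ge c_1(T+P)-\mu N, \tag{2.6}$$
$$H_N-\mu N\ge cP+\mu N-C\mu^2L^3, \tag{2.7}$$
$$G^P_{L+2}(w,\mu)\le G^D_L(w,\mu)\le G^P_L(w,\mu)+CL^{5/2}. \tag{2.8}$$

*Proof.* Choose $\vartheta$ supported in a cube of side $L-2$, with $|\nabla\vartheta|\le L^{-1/2}$, and equal to $\pi/2$ outside a volume fraction $CL^{-1/2}$. Let $u\ge-C$ be a bounded potential supported in $B_1$. The left side of (2.5) is at least $G^D_L(u,\mu)\|\psi\|^2$. Average over translations of $\vartheta$, as in [5]. The cross terms in the kinetic energy average to zero. For $0\le\mu\le1$ we obtain
$$H_N(u)-\mu N\ge G^D_L(u,\mu)-CL^{-1/2}(P+N). \tag{2.9}$$

Apply this with $u=w-\varepsilon1_{B_1}$ and zero chemical potential, so that $G^D_L=0$. Together with $T\le H_N(w)+MP$, this gives (2.6) for large $L$. Then (2.4) with $\omega=1$ gives (2.7).

Since $G^P_L\le0$, it is attained, by a state with $N\le C\mu L^3$ and $\langle P\rangle\le C\mu^2L^3$. Inserting this state in (2.9) with $u=w$ gives the second inequality in (2.8). The first follows by embedding the cube in the larger torus. ∎

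## 3. A local energy inequality

Fix $w\in\mathcal V$ and an $N$ minimizing $E_N-\mu N$. Thus
$$E_{N-k}\ge E_N-k\mu\qquad(0\le k\le N). \tag{3.1}$$

**Lemma 3.1.** *Let $Z\subset\Lambda$ be finite and nonempty, and let $z_1,\dots,z_N\in Z$. On $L^2(\Lambda^N)$,*
$$H_N-E_N\ge c_0\sum_{j=1}^N\frac{1_{\{|x_j-z_j|<\xi\}}}{|x_j-z_j|^2}-\frac{C|Z|}{\xi},$$
*with $c_0,C>0$ independent of $Z$.*

*Proof.* We remove the particles near $Z$ and apply (3.1) to the others. By (2.6) and (3.1), for every $I$,
$$H_N-E_N\ge c_1H_I(1_{B_1})-2\mu|I|-M\sum_{i\in I,\,j\notin I}1_{\{|x_i-x_j|\le1\}}.$$
The IMS formula and (2.5) give
$$\begin{aligned}\langle\psi,(H_N-E_N)\psi\rangle\ge{}&c_1\sum_j\|\nabla_j(s_j\psi)\|^2-\sum_j\big\langle\psi,\big(2\mu s_j^2+|\nabla\vartheta(x_j)|^2\big)\psi\big\rangle\\&+\sum_{i<j}\big\langle\psi,1_{\{|x_i-x_j|\le1\}}\big[c_1s_i^2s_j^2-M(s_i^2+s_j^2-2s_i^2s_j^2)\big]\psi\big\rangle.\end{aligned}$$

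Let $d(x)=\operatorname{dist}(x,Z)$. Use this inequality with
$$\vartheta_m=\tfrac\pi2\min\{1,(m+1-d/\xi)_+\},\qquad m=1,2,\dots,$$
and average with weights $(1-\theta)\theta^{m-1}$, where $\frac12<\theta<1$. Put $\nu=\lfloor d/\xi\rfloor$ and $\omega=\theta^\nu$.

For $m\ge\nu(x_j)+1$ we have $s_j=1$ locally. The kinetic terms therefore average to at least $c_1T_\omega$. The negative one-body term is bounded by $5\mu$ and vanishes almost everywhere if $m<\nu(x_j)$. These terms average to at least $-C\mu N_\omega$.

Consider a pair at distance at most $1$, and write $\nu=\nu(x_i)$. The square bracket equals $c_1$ if $m\ge\nu+2$, and equals $0$ if $m\le\nu-2$. For the three remaining values of $m$ it is at least $-M$. Its average is at least
$$\theta^\nu\big(c_1\theta-3M(1-\theta)\theta^{-2}\big)\ge\tfrac12c_1\omega(x_i),$$
once $\theta$ is fixed close enough to $1$.

Using (2.4) and $\int\omega\le C|Z|\xi^3$, we conclude that
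$$H_N-E_N\ge\tfrac12c_1(T_\omega+P_\omega)-C\mu N_\omega\ge c(T_\omega+\mu N_\omega)-C|Z|/\xi.$$
On $B(z_j,\xi)$ we have $\omega=1$. The local Hardy inequality $\int_{B_\xi}|x|^{-2}|u|^2\le C\int_{B_\xi}(|\nabla u|^2+\xi^{-2}|u|^2)$ finishes the proof. ∎

## 4. Bounds on the correlation functions

Let $\Psi>0$ be the normalized ground state of $H_N$, with expectation $\langle\cdot\rangle$. It is symmetric and translation invariant, and lies in $W^{2,p}$ for all $p<\infty$. For $x\in\Lambda^k$, integrate over the remaining variables $X$ and define
$$\rho_k=\frac{N!}{(N-k)!}\int\Psi^2\,dX,\qquad D_k=\frac{N!}{(N-k)!}\sum_{i\le k}\int|\nabla_i\Psi|^2\,dX,$$
$$\tau_k=D_k+\Big(1+\sum_{i<j\le k}w_+(x_i-x_j)\Big)\rho_k.$$
All three are set to zero for $k>N$.

**Proposition 4.1.** *For every $k\ge1$, every $0<\alpha<1$ and every unit ball $B\subset\Lambda^k$,*
$$\|\rho_k\|_\infty+\int_B\tau_k\le C_{k,\alpha}\,\mu^{\alpha k}.$$

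*Proof.* The first two steps are Agmon-type estimates. They combine Lemma 3.1 with the identity
$$\langle F\Psi,(H_N-E_N)F\Psi\rangle=\langle|\nabla F|^2\rangle$$
for real Lipschitz $F$. Put $\gamma=(c_0/8)^{1/2}$.

*Step 1: particle numbers.* Let $n_\ell$ count the particles in $B(z,\ell)$, where $\ell\le\xi/2$. Take
$$F=\exp\Big(\gamma\sum_j\min\{1,(2-|x_j-z|/\ell)_+\}\Big).$$
Then $|\nabla F|^2\le\gamma^2\ell^{-2}n_{2\ell}F^2$. Lemma 3.1 with $Z=\{z\}$ gives $\langle F^2n_{2\ell}\rangle\le b\langle F^2\rangle$, where $b=C\ell^2/\xi$. Hence at least half of $\langle F^2\rangle$ comes from $\{n_{2\ell}\le2b\}$, and
$$\langle e^{2\gamma n_\ell}\rangle\le\langle F^2\rangle\le2e^{4\gamma b}.$$
It follows that
$$\langle n_\ell^k\rangle\le C_k(1+\ell^2/\xi)^k. \tag{4.1}$$

*Step 2: a first power of $\mu$.* Let $\ell_0=\mu^{-1/8}$ and $\ell_1=\mu^{-1/4}$. Given $z_1,\dots,z_k$, take $F=\prod_{i\le k}g(x_i-z_i)$ with
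$$g(x)=e^{-|x|/\ell_1}\max\Big\{1,\frac{\ell_0}{\max(1,|x|)}\Big\}^{\gamma}.$$
We have $|\nabla\log g|^2\le2\mu^{1/2}+2\gamma^2|x|^{-2}1_{\{|x|\le\ell_0\}}$. Let $\mathcal B$ be the event that $|x_i-z_i|\le\ell_0$ for some $i\le k$. Lemma 3.1 gives
$$\tfrac12c_0\mu^{1/4}\langle F^21_{\mathcal B}\rangle\le C_k\mu^{1/2}\langle F^2\rangle.$$
For small $\mu$, at least half of $\langle F^2\rangle$ thus comes from the complement of $\mathcal B$. Therefore
$$\frac{N!}{(N-k)!}\langle F^2\rangle\le2\Big\langle\prod_{i\le k}\sum_{j=1}^Ne^{-2|x_j-z_i|/\ell_1}\Big\rangle\le C_k.$$
The last bound follows by covering with balls of radius $\ell_1$ and using (4.1) with the Hölder and Minkowski inequalities. Since $g\ge c\ell_0^\gamma$ on $B_1$,
$$\int_{\prod_iB(z_i,1)}\rho_k\le C_k\mu^{\alpha_0k},\qquad\alpha_0=\gamma/4. \tag{4.2}$$
The exponent $\alpha_0$ does not depend on $k$.

*Step 3: an elliptic inequality.* We use the Schrödinger inequalities of M. and T. Hoffmann-Ostenhof [9]. Put
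$$V_k=\sum_{i<j\le k}w(x_i-x_j),\quad W=\sum_{i\le k<j}w_-(x_i-x_j),\quad R_k=\frac{N!}{(N-k)!}\int W\Psi^2\,dX.$$
Multiply the eigenvalue equation by $\Psi$, integrate over $X$, and use (3.1). This gives
$$\tfrac12\Delta\rho_k\ge D_k+(V_k-k\mu)\rho_k-R_k. \tag{4.3}$$
Since $D_k\ge|\nabla\sqrt{\rho_k}|^2$,
$$\sqrt{\rho_k}\,(-\Delta+V_k)\sqrt{\rho_k}\le k\mu\rho_k+R_k. \tag{4.4}$$

For large $L$, every ball of radius $\xi$ in $\Lambda^k$ has a lift to $\mathbb R^{3k}$ on which the periodic and Euclidean interactions agree. With $\varphi$ from Lemma 2.2, (4.4) implies on this lift
$$-\operatorname{div}\big(\varphi^2\nabla(\rho_k/\varphi^2)\big)\le2k\mu\rho_k+2R_k.$$
The operator is uniformly elliptic. The De Giorgi–Moser local bound for nonnegative subsolutions [8, Theorem 4.1] gives, for $1\le\ell\le\xi/4$ and $p=3k$,
$$\sup_{B(z,\ell)}\rho_k\le C_k\Big[\operatorname{avg}_{B(z,2\ell)}\rho_k+\ell^2\big(\operatorname{avg}_{B(z,2\ell)}R_k^p\big)^{1/p}\Big]. \tag{4.5}$$

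*Step 4: iteration.* Call $\alpha$ *admissible* if, for every $k$, we have $\|\rho_k\|_\infty\le C_k\mu^{\alpha k}$ for small $\mu$ and large $L$.

By Hölder's inequality, $R_k^p\le\rho_k^{p-1}\frac{N!}{(N-k)!}\int W^p\Psi^2dX$. Expand $W^p$ and apply (4.2) to $\rho_{k+1},\dots,\rho_{k+p}$. Then (4.5) with $\ell=1$ gives
$$\|\rho_k\|_\infty\le C_k\mu^{\alpha_0k}+C_k\|\rho_k\|_\infty^{1-1/p}\mu^{\alpha_0k/p}.$$
The norm is finite, so $\alpha_0$ is admissible.

Let $\alpha\in(0,1)$ be admissible. Take $0<t<\alpha$ and $\ell=\mu^{-t/2}$. We have $R_k\le C_k\|\rho_{k+1}\|_\infty$, so (4.1) and (4.5) give
$$\|\rho_k\|_\infty\le C_k\big(d^k+\mu^{-t}\|\rho_{k+1}\|_\infty\big),\qquad d=\mu^{3t/2}+\mu^{(1+t)/2}.$$
Since $\mu^{-t}d\le2$, iterating $J$ times gives
$$\|\rho_k\|_\infty\le C_{k,J}\big(d^k+\mu^{(\alpha-t)J}\big).$$
Taking $J$ large shows that $\min\{3t/2,(1+t)/2\}$ is admissible. This continuous function exceeds $t$ throughout $(0,1)$. The supremum of the admissible exponents is therefore at least $1$.

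Finally, integrate (4.3) against a nonnegative smooth bump equal to $1$ on $B$. This gives $\int_B\tau_k\le C_k(\|\rho_k\|_\infty+\|\rho_{k+1}\|_\infty)$. ∎

## 5. The Schur complement and the pair density

Let $\kappa>0$ and $\phi\in H^2(\mathbb R^3)$. Define the renormalized amplitude $\vartheta$ by
$$(-2\Delta+\kappa^2)\vartheta=(h+\kappa^2)\phi.$$
With $\mathcal R=(h+\kappa^2)^{-1}$, this says
$$\phi=(1-\mathcal Rw)\vartheta,\qquad w\phi=(w-w\mathcal Rw)\vartheta.$$
This resembles the renormalization of [3, 4], with a mass in place of the momentum cutoff. Put $\Pi\phi=\int_{B_2}f\phi\big/\int_{B_2}f^2$. The denominator is bounded below because $a(w)\le1$.

**Lemma 5.1.** *Uniformly in $\kappa>0$,*
$$\kappa^2\|\phi\|^2_{L^2(B_2)}+\|\phi-f\,\Pi\phi\|_*^2\le CD,\qquad D:=\int_{B_2}\big(|\nabla\vartheta|^2+\kappa^2|\vartheta|^2\big).$$

*Proof.* First let $\kappa\le1$, and let $m$ be the mean of $\vartheta$ on $B_2$. Then $\|\vartheta-m\|_{H^1(B_2)}^2+\kappa^2|m|^2\le CD$. Put
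$$f_\kappa=f+a(w)(1-\beta)\frac{1-e^{-\kappa|y|/\sqrt2}}{|y|}.$$
Direct computation gives $\|f_\kappa-f\|_*\le C\kappa$ and $(h+\kappa^2)f_\kappa=\kappa^2+e_\kappa$, where $e_\kappa$ is supported in $B_2$ and $\|e_\kappa\|_2\le C\kappa$.

The function $r=\phi-mf_\kappa-(1-\beta)(\vartheta-m)$ lies in $H^2(\mathbb R^3)$. Since $w(1-\beta)=0$, it satisfies
$$(h+\kappa^2)r=(-2\Delta+\kappa^2)\big(\beta(\vartheta-m)\big)-me_\kappa.$$
Testing with $r$ and using (2.2) gives $\|r\|_*^2+\kappa^2\|r\|_2^2\le CD$. Hence
$$\kappa^2\|\phi\|^2_{L^2(B_2)}+\|\phi-mf\|_*^2\le CD.$$
For $\kappa>1$ the same argument applies with $m=0$. In both cases $|\Pi\phi-m|\le C\|\phi-mf\|_*$, which proves the lemma. ∎

For a bounded radial $q$ supported in $B_1$, put
$$\|q\|_w=\sup_{0\ne\phi\in H^1(B_2)}\frac{\int|q||\phi|^2}{\|\phi\|_*^2}\le\|q\|_\infty.$$
We regard $\rho_2$ as a function of $y=x_1-x_2$.

**Proposition 5.2.** *If $\int qf^2=0$, then for every $\delta\in(0,1)$,*
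$$\Big|\int q\rho_2\Big|\le C_\delta\|q\|_w\,\mu^{3-\delta}.$$

*Proof.* We may assume $N\ge2$ and $\|q\|_w=1$. Put $\sigma=\mu^{1-\delta/4}$. Proposition 4.1 bounds the $k$-body quantities by $C\sigma^k$, and $\sigma^4/\mu=\mu^{3-\delta}$.

*Step 1: the pair equation.* Let $\mathfrak H=L^2(\Lambda\times\Lambda^{N-2})$. For a function $F$ on $\Lambda^N$, define an $\mathfrak H$-valued function of $y\in\mathbb R^3$ by
$$\widehat F(y)(z,X)=\Big(\frac{N(N-1)}{L^3}\Big)^{1/2}F\Big(z+\frac y2,z-\frac y2,X\Big).$$
Then $\|\widehat\Psi(y)\|^2=\rho_2(y)\le C\sigma^2$. By (3.1), the operator
$$A=-\tfrac12\Delta_z+H_{N-2}-E_N+3\mu$$
on $\mathfrak H$ satisfies $A\ge\mu$. It does not depend on $y$. Set
$$\chi=\prod_{j\ge3}\big(1-\beta(x_1-x_j)\big)\big(1-\beta(x_2-x_j)\big),\qquad S=-2\nabla\chi\cdot\nabla\Psi-\Psi\Delta\chi,$$
with derivatives in all $3N$ variables. Then $(H_N-E_N)(\chi\Psi)=S$. Where $\chi\ne0$, particles $1$ and $2$ do not interact with the others. Hence, for $|y|\le3\xi$,
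$$(h+A-3\mu)\widehat{\chi\Psi}=\widehat S. \tag{5.1}$$

Let $\zeta(y)=\beta(y/\xi)$ and $\Phi=\zeta\widehat{\chi\Psi}$. On all of $\mathbb R^3$,
$$(h+A)\Phi=Y:=\zeta\widehat S+Y_0+\operatorname{div}Y_1,$$
where $Y_0=(3\mu\zeta+2\Delta\zeta)\widehat{\chi\Psi}$ and $Y_1=-4(\nabla\zeta)\widehat{\chi\Psi}$. These satisfy
$$\|Y_0(y)\|\le C\mu\sigma,\qquad\|Y_1(y)\|\le C\mu^{1/2}\sigma1_{\{|y|\ge\xi\}}. \tag{5.2}$$

*Step 2: almost orthogonality of the three-body remainder.* For $m\in\mathbb Z^3$ with $|m|\le3\xi$, let $Q_m$ be the unit cube centred at $m$. Define $S_m\in\mathfrak H$ by
$$S_m(z,X)=\Big(\int_{Q_m}|\widehat S(y)(z,X)|^2dy\Big)^{1/2}.$$
It is supported in the set $\mathcal A_m$ where some $x_j$, $j\ge3$, is within distance $3$ of $z+m/2$ or $z-m/2$. We claim that
$$\langle S_m,S_{m'}\rangle\le C\sigma^4+C\sigma^3\,1_{\{\min(|m-m'|,|m+m'|)\le12\}}. \tag{5.3}$$

Let $\sum'$ run over the $j\ge3$ with $x_j$ within distance $2$ of $x_1$ or $x_2$, and let $n$ be their number. Differentiating $\chi$ gives
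$$|S|^2\le Cn^3\sum\nolimits'_j\big(\Psi^2+|\nabla_1\Psi|^2+|\nabla_2\Psi|^2+|\nabla_j\Psi|^2\big).$$
In $\|1_{\mathcal A_{m'}}S_m\|^2$, expand $n^3$ as a sum over particles, and bound $1_{\mathcal A_{m'}}$ by a sum over particles. By symmetry, the result is at most a bounded number of terms $CL^{-3}\int\tau_k$ with $3\le k\le7$. Each integral is over a set covered by $CL^3$ unit balls in $\Lambda^k$.

If both $|m\pm m'|>12$, the particle responsible for $\mathcal A_{m'}$ differs from those in $\sum'$, so $k\ge4$. Now (5.3) follows from Proposition 4.1 and
$$\langle S_m,S_{m'}\rangle\le\|1_{\mathcal A_{m'}}S_m\|\,\|1_{\mathcal A_m}S_{m'}\|.$$

*Step 3: the renormalized amplitude is nearly constant.* Let $p_t$ be the kernel of $e^{2t\Delta}$, and put
$$\Theta=(-2\Delta+A)^{-1}Y=\int_0^\infty e^{-tA}\,p_t*Y\,dt.$$
Write $\|\cdot\|_{B_2}$ for the norm of $L^2(B_2;\mathfrak H)$. Let $k_t$ be any of the kernels $\partial_ip_t$ and $t^{-1/2}p_t$.

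Both $\int|k_t|$ and $\int|y||\nabla k_t|$ are at most $Ct^{-1/2}$. Thus (5.2) gives
$$\|k_t*(Y_0+\operatorname{div}Y_1)\|_{B_2}\le Ct^{-1/2}\mu\sigma.$$
Put $b_m=\int_{B_2-Q_m}|k_t|$, where $B_2-Q_m$ is the set of differences. Then
$$\sum_mb_m\le Ct^{-1/2},\qquad\max_mb_m\le Ct^{-1/2}\min(1,t^{-3/2}).$$
Apply Young's inequality for each fixed $(z,X)$, and then (5.3):
$$\|k_t*(\zeta\widehat S)\|_{B_2}\le\Big\|\sum_mb_mS_m\Big\|\le Ct^{-1/2}\big(\sigma^2+\sigma^{3/2}\min(1,t^{-3/4})\big).$$

We have $\|e^{-tA}\|\le e^{-\mu t}$ and $\|A^{1/2}e^{-tA}\|\le Ct^{-1/2}e^{-\mu t/2}$. Integrating over $t$ and using $\sigma\ge\mu$,
$$\|\nabla\Theta\|_{B_2}+\|A^{1/2}\Theta\|_{B_2}\le C\big(\mu^{1/2}\sigma+\mu^{-1/2}\sigma^2+\sigma^{3/2}\big)\le C\mu^{-1/2}\sigma^2.$$
Apply Lemma 5.1 to each component of $\Phi$ in an eigenbasis of $A$, and sum. With $\phi_0=\Pi\Phi\in\mathfrak H$ and $r=\Phi-f\phi_0$, this gives
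$$\|A^{1/2}\phi_0\|^2+\|A^{1/2}\Phi\|_{B_2}^2+\|r\|_*^2\le C\mu^{3-\delta}. \tag{5.4}$$

*Step 4: conclusion.* For $y\in B_2$, we have $\chi=1$ and $S=0$ outside $\mathcal A_0$, a set that does not depend on $y$. The bound on $\tau_3$ gives $\|1_{\mathcal A_0}\widehat\Psi\|_*^2\le C\sigma^3$. Hence
$$\int|q|\big(\rho_2-\|\Phi\|^2\big)\le C\sigma^3,\qquad\|1_{\mathcal A_0}\phi_0\|^2\le C\sigma^3. \tag{5.5}$$
Since $\int qf^2=0$,
$$\int q\|\Phi\|^2=\int q\|r\|^2+2\Big\langle\phi_0,\int qf\Phi\Big\rangle.$$
The first term is controlled by (5.4).

For the second, let $g\in\dot H^1$ solve $hg=qf$. By (2.2), $\|g\|_*\le C$. The function $g$ is radial, so it equals $c/|y|$ outside $B_1$. Green's formula gives $8\pi c=\int f\,hg=\int qf^2=0$. Thus **$g$ is supported in $B_1$**, and (5.1) gives
$$\int qf\Phi=\int g\,h\Phi=\int g\big((3\mu-A)\Phi+\widehat S\big).$$
By (5.3), (5.4) and (5.5),
$$\Big|\Big\langle\phi_0,\int qf\Phi\Big\rangle\Big|\le C\Big(\mu\sigma^2+\|A^{1/2}\phi_0\|\,\|A^{1/2}\Phi\|_{B_2}+\|1_{\mathcal A_0}\phi_0\|\,\|\widehat S\|_{B_2}\Big)\le C\mu^{3-\delta}.$$
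Together with (5.5), this proves the proposition. ∎

## 6. Proof of Theorem 1

Choose the unit of length so that $v$, and $v'$ if present, are supported in $B_{1/2}$. A scattering length never exceeds the range, so $0<a\le\frac12$. Write $v_n=\min(v,n)$.

### Step 1: a path to a repulsive potential

For suitable $n_0$ and $\varepsilon_0>0$, the potential $w_0=v_{n_0}-\varepsilon_01_{B_{1/2}}$ is bounded and subcritical. The scattering solution of $v_{n_0}$ solves a radial ODE with bounded potential, so it does not vanish identically on $B_{1/2}$. Using it as a trial function gives $a(w_0)<a(v_{n_0})\le a$.

For $0<\gamma<1$, let $w_j(x)=\gamma^{-2j}w_0(x/\gamma^j)$. These potentials are subcritical, by scaling. If $f_0$ is the bounded scattering solution of $w_0$, then for $0\le s\le1$,
$$8\pi a\big((1-s)w_0+sw_1\big)\le8\pi a(w_0)+\|f_0\|_\infty^2\|w_1-w_0\|_1.$$
Fix $\gamma$ so close to $1$ that the right side is less than $8\pi a$. By scaling, the scattering length is less than $a$ on every segment $[w_j,w_{j+1}]$.

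Stop at a $J$ for which $w_J$ is supported in $B_{a/2}$, and redefine $w_{J+1}=1_{B_{a/2}}$. On the last segment the scattering length is at most $a/2$. Let $\mathcal V$ be the class generated by $w_0,\dots,w_{J+1}$. It contains $v_n$ for all $n\ge n_0$.

### Step 2: keeping the scattering length fixed

Put $\mathcal G(w)=L^{-3}G_L^P(w,\mu)$. Along a $C^1$ path of bounded potentials in $\mathcal V$, this function is Lipschitz, by (2.7). The variational principle gives, almost everywhere,
$$\frac{d}{ds}\mathcal G(w(s))=\frac12\int\dot w(s)\,\rho_2, \tag{6.1}$$
where $\rho_2$ belongs to a minimizing ground state for $w(s)$.

If $w\in\mathcal V$ and $a(w)\le a$, then $f\ge\frac12$ on $\partial B_1$. Since $f$ is radial and $\|f\|_*\le C$, it follows that $\int_{B_1}f^2\ge c$. By (2.3), there is a unique $t(w)\ge0$ such that
$$w^\sharp=w+t(w)1_{B_1}$$
has scattering length $a$, and $t(w)\le C(a-a(w))$. By (6.1) and Proposition 4.1,
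$$|\mathcal G(w^\sharp)-\mathcal G(w)|\le C\big(a-a(w)\big). \tag{6.2}$$

Let $w+sq$, $0\le s\le1$, be a segment in $\mathcal V$ on which the scattering length is at most $a$. By the implicit function theorem, $(w+sq)^\sharp$ is a $C^1$ path with derivative
$$q-\frac{\int qf^2}{\int_{B_1}f^2}\,1_{B_1},$$
where $f$ is its scattering solution. This derivative has zero integral against $f^2$. Proposition 5.2 and (6.1) therefore give
$$\big|\mathcal G((w+q)^\sharp)-\mathcal G(w^\sharp)\big|\le C\mu^{3-\delta}\int_0^1\|q\|_{w+sq}\,ds. \tag{6.3}$$

Let $\bar w=w_{J+1}^\sharp$. It is bounded and nonnegative, has scattering length $a$, and depends only on $a$. Summing (6.3) over the segments of Step 1,
$$|\mathcal G(w_0^\sharp)-\mathcal G(\bar w)|\le C\mu^{3-\delta}. \tag{6.4}$$

### Step 3: from $w_0$ to $v_n$, uniformly in $n$

Write $v_n=w_0+u$ with $u\ge0$. Divide the radial interval $[0,1]$ into intervals $I$ of length $\eta=1/\lceil\mu^{-6}\rceil$. Call $I$ *saturated* if $\int_Iu(r)\,dr>1/\eta$. Obtain $\tilde u$ from $u$ by multiplying it, on each saturated interval, by the constant that reduces this integral to $1/\eta$. Put $\tilde w=w_0+\tilde u\le v_n$.

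We have $s\tilde u\le(w_0+s\tilde u)_++M$ and $\int_0^1\tilde u\,dr\le\eta^{-2}$. The trace inequality $\int_{|y|=r}|\phi|^2\le C\|\phi\|_{H^1(B_2)}^2$ holds uniformly for $r\le1$. Hence
$$\|\tilde u\|_{w_0+s\tilde u}\le C\min(s^{-1},\eta^{-2}),$$
and (6.3) gives
$$|\mathcal G(\tilde w^\sharp)-\mathcal G(w_0^\sharp)|\le C\mu^{3-\delta}\log(1/\mu). \tag{6.5}$$

To compare $\tilde w$ with $v_n$, define for $w\in\mathcal V$
$$\mathcal J(w)=\min_{g-1\in H_0^1(B_2)}\int_{B_2}\big(2|\nabla g|^2+wg^2-2g\big).$$
By (2.2), the minimizer is unique, radial and nonnegative. It satisfies $hg=1$ and $\|g\|_*\le C$. The derivative of $\mathcal J$ in a direction $q$ is $\int qg^2$.

The Cauchy–Schwarz inequality and Proposition 4.1 give $R_2\le C\sqrt{\rho_2}$. By (4.4), $h\sqrt{\rho_2}\le C$ in $B_2$. The weak maximum principle then gives $\sqrt{\rho_2}\le Cg$, and likewise $|f|\le Cg$. Integrate (6.1) and (2.3) along the increasing segment from $\tilde w$ to $v_n$. This yields
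$$|\mathcal G(v_n)-\mathcal G(\tilde w)|+|a(v_n)-a(\tilde w)|\le C\big(\mathcal J(v_n)-\mathcal J(\tilde w)\big). \tag{6.6}$$

In terms of $\Gamma(r)=rg(r)$, the functional defining $\mathcal J$ is, up to an additive constant,
$$4\pi\int_0^2\big(2\Gamma'^2+w\Gamma^2-2r\Gamma\big)\,dr,\qquad\Gamma(0)=0,\quad\Gamma(2)=2.$$
Its minimizer for $\tilde w$ satisfies $\int_0^2(\Gamma'^2+\tilde u\Gamma^2)\,dr\le C$. On a saturated interval, both the minimum and the oscillation of $\Gamma$ are therefore $O(\eta^{1/2})$. Thus $\Gamma\le\tau:=C\eta^{1/2}$ there.

The function $\frac2{2-\tau}(\Gamma-\tau)_+$ has the right boundary values and vanishes wherever $v_n\ne\tilde w$. It is at most $(1+\tau)\Gamma$, it differs from $\Gamma$ by $O(\tau)$, and its derivative is at most $(1+\tau)|\Gamma'|$ in modulus. Using it as a trial function gives
$$\mathcal J(v_n)-\mathcal J(\tilde w)\le C\tau\le C\mu^3.$$

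The scattering solutions of $v_n$ are bounded in $1+\dot H^1$. Weak compactness and monotone convergence give $a(v_n)\uparrow a$. Take $n$ so large that $a-a(v_n)\le\mu^3$. Combine (6.2) for $\tilde w$ with (6.4)–(6.6). Since $\delta>0$ is arbitrary, the logarithm can be absorbed, and
$$|\mathcal G(v_n)-\mathcal G(\bar w)|\le C_\delta\,\mu^{3-\delta}, \tag{6.7}$$
uniformly for large $n$ and $L$.

### Step 4: the thermodynamic limit

For fixed $L$, monotone convergence of forms with compact resolvent gives $G_L^D(v_n,\mu)\uparrow G_L^D(v,\mu)$. Here (2.7) bounds the relevant particle numbers uniformly in $n$.

We use the standard existence and convexity of the thermodynamic energy, and the equivalence of ensembles [14, Section 3.5]. For small $\rho$ they give
$$G_v(\mu):=\lim_{L\to\infty}\frac{G^D_L(v,\mu)}{L^3}=\inf_{\rho'\ge0}\big(e_v(\rho')-\mu\rho'\big),\qquad e_v(\rho)=\sup_{\mu\ge0}\big(G_v(\mu)+\mu\rho\big).$$
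Insert (2.8) in (6.7), let $n\to\infty$, and then let $L\to\infty$. We obtain
$$|G_v(\mu)-G_{\bar w}(\mu)|\le C_\delta\,\mu^{3-\delta}.$$

By Theorem A, $G_{\bar w}(\mu)\le-c\mu^2$ for small $\mu$, and so the same holds for $G_v$. Both concave functions $G(\mu)+\mu\rho$ vanish at $\mu=0$ and are negative at $\mu=C\rho$. Their suprema may therefore be restricted to $[0,C\rho]$, and
$$|e_v(\rho)-e_{\bar w}(\rho)|\le C_\delta\,\rho^{3-\delta}.$$
Theorem A for $\bar w$ proves part 1. Since $\bar w$ depends only on $a$, part 2 follows too. ∎

## 7. The binding threshold

### Proof of Proposition 2

Necessity is immediate, because $v_-$ is bounded. For sufficiency, assume that $v$ is supported in $B_1$. By Lemma 2.1(b),
$$H_N(v)=\lambda^{-1}H_N(v_+-\lambda v_-)+(1-\lambda^{-1})H_N(v_+)\ge\varepsilon P$$
on $L^2(\mathbb R^{3N})$, for some $\varepsilon>0$. This settles the bounded case.

Suppose there is a hard core of radius $b>0$, and let $t_i=\min_{j\ne i}|x_i-x_j|$. For small $\eta$, let $\vartheta(t)$ equal $\pi/2$ for $t\le b+\eta^2$ and $0$ for $t\ge b+\eta$, and be affine in $\log(t-b)$ in between. Put
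$$J_I=\prod_{i\in I}\cos\vartheta(t_i)\prod_{i\notin I}\sin\vartheta(t_i).$$
Then $\sum_IJ_I^2=1$ and $\sum_I|\nabla J_I|^2=2\sum_i\vartheta'(t_i)^2$.

Where $J_I\ne0$, the particles of $I$ have no neighbour within distance $b$. For large $n$ their Hamiltonian is therefore $H_I(v_n)=H_I(v)$. Every other particle has $t_i<b+\eta$.

The number of pairs at distance at most $1$ that are not contained in $I$ is at most $C(P_b+|I^c|)$. To see this, tile space by cubes of diameter $b/2$, and let $d_Q$ count the particles of $I^c$ in $Q$. Then $n_Q\le1+d_Q$, so the number of such pairs is at most $C\sum_Q(d_Q+d_Q^2)\le C(P_b+|I^c|)$.

The IMS formula now gives
$$H_N(v_n)\ge\varepsilon P+(n-C)P_b-\sum_iU(t_i),\qquad U=2\vartheta'^2+C1_{[b,b+\eta]}.$$
Moreover, $\delta_\eta:=\int U(t)(t-b)\,dt\to0$ as $\eta\to0$.

Following Dyson [6], fix all particles except $i$, and decompose their Voronoi cells into rays from their centres. Cut each ray at radius $b+\eta$. Rays of length at most $b$ do not contribute. On a ray of length $\ell>b$, use
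$$|\psi(t)|^2\le2|\psi(b)|^2+2(t-b)\int_b^\ell|\psi'|^2$$
and the trace inequality on $[b/2,b]$. This gives
$$\int_b^\ell U|\psi|^2\,dt\le3\delta_\eta\int_{b/2}^\ell|\psi'|^2\,dt+C_\eta\int_{b/2}^b|\psi|^2\,dt.$$
The radial weight $t^2$ is bounded above and below on these intervals. Hence $\sum_iU(t_i)\le C\delta_\eta T+C_\eta P_b$.

For large $n$ we obtain $H_N(v_n)\ge\varepsilon P-C\delta_\eta T$. Since $T\le H_N(v_n)+\|v_-\|_\infty P$, choosing $\eta$ small and then $n$ large gives $H_N(v_n)\ge cP$. ∎

### Proof of Proposition 3

Let
$$v(x)=\begin{cases}+\infty,&|x|<\frac12\ \text{ or }\ 1<|x|<3,\\-\lambda,&\frac12\le|x|\le1,\\0,&|x|\ge3.\end{cases}$$
On configurations of finite potential energy, the relation $|x_i-x_j|\le1$ is transitive, so the particles form clusters. Configurations with different cluster partitions are at positive distance from each other. The quadratic form is therefore a direct sum over partitions.

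For $k\ge2$, let $t_k$ be the lowest kinetic energy, in relative coordinates, of a normalized $H^1$ function supported in
$$\{\tfrac12\le|x_i-x_j|\le1\ \text{ for all }i<j\le k\}.$$
It is finite for $k=2$, infinite for large $k$, and attained when finite. Choose $\lambda=\min_{k\ge2}t_k/\binom k2$.

Every cluster then has nonnegative internal energy, so $v$ is non-binding. The inner shell contributes a nonnegative amount to the scattering functional, so $a=3$.

For some $k\ge2$ there is a $k$-cluster state with zero internal energy. Put all particles in such clusters, and keep their centres of mass at mutual distance at least $5$. Different clusters then do not interact. The centres form a hard-sphere gas with diameter $5$, density $\rho/k$ and kinetic energy $-k^{-1}\Delta$. Dyson's upper bound [6] gives
$$e_v(\rho)\le\frac{4\pi\cdot5}{k^3}\,\rho^2(1+o(1))\le\frac5{24}\,4\pi a\rho^2(1+o(1)).\qquad∎$$
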